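\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Nodal sets with arbitrary frequencies]
{Unique continuation and nodal sets in homogenization with arbitrary frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove doubling inequalities and bounds on the measure of nodal sets for elliptic equations with multiscale or quasiperiodic coefficients. The constants are independent of the scales and frequencies, and no separation or Diophantine condition is assumed. The proof regards the equation as a leafwise equation on a torus, and uses the method of \'Alvarez L\'opez--Kordyukov and So--Su for estimating transverse derivatives without a spectral gap.
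\end{abstract}

\maketitle

\section{Introduction}

Let $a$ be a symmetric, uniformly elliptic, Lipschitz matrix field, and let $u\neq0$ be a bounded solution of $\dv(a\nabla u)=0$ in the ball $B_2\subset\R^d$ with
\begin{equation}\label{Hyp}
\sup_{B_2}|u|\le N\sup_{B_1}|u| .
\end{equation}
By the work of Garofalo and Lin \cite{GL}, such an inequality persists on all smaller balls. By Hardt and Simon \cite{HS} and Han and Lin \cite{HL}, it also controls the size of the nodal set. That is,
\begin{equation}\label{Goal}
\sup_{B_{2r}(x)}|u|\le C\sup_{B_r(x)}|u|\quad (|x|\le 1,\ r\le\tfrac12),
\qquad
\cH^{d-1}\big(\{u=0\}\cap B_1\big)\le C .
\end{equation}
The constant depends on the Lipschitz norm of $a$, so these results give no uniform information when $a$ oscillates rapidly. For $a(x)=A(x/\eps)$ with $A$ periodic and Lipschitz, Lin and Shen \cite{LS} proved estimates of the form \eqref{Goal} with $C$ independent of $\eps$. Kenig, Zhu and Zhuge \cite{KZZ} made the dependence on $N$ explicit, and Armstrong, Kuusi and Smart \cite{AKS} obtained much sharper unique continuation estimates on large scales. All these works use that a single homogenized operator approximates the equation at every scale well above $\eps$.

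There is no such operator for a multiscale coefficient $A(x/\eps_1,\dots,x/\eps_n)$ with arbitrary $\eps_i$, or more generally for
\begin{equation}\label{Coeff}
a(x)=A(Mx),\qquad A \text{ defined on } \T^m,\quad M \text{ an arbitrary real } m\times d \text{ matrix}.
\end{equation}
Integer combinations of the frequencies may nearly cancel, and so create oscillations at new length scales. Regularity theory for \eqref{Coeff} was first developed under Diophantine or separation conditions, cf.\ \cite{Ko}, \cite{AS}, \cite{NSX}. Niu and Zhuge removed these conditions for the H\"older and $W^{1,p}$ estimates \cite{NZ1,NZ2}, and Niu, Wang, Xu and Zhuge \cite{NWXZ} recently did so for the Lipschitz estimate. These are upper bounds for solutions, and they do not imply the lower bounds contained in \eqref{Goal}. Indeed, equations with H\"older coefficients satisfy the Lipschitz estimate, yet may have nonzero solutions that vanish on an open set \cite{Mi}. To our knowledge the problem of extending the theorem of Lin and Shen to \eqref{Coeff} has remained open, even for two scales.

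We solve this problem by showing that \eqref{Goal} holds for the coefficients \eqref{Coeff}, with $A$ Lipschitz and with a constant independent of $M$ (Theorems \ref{Doubling} and \ref{Nodal}). We in fact bound the volume of every tubular neighborhood of the nodal set. Unlike the constant of \cite{KZZ}, ours is not explicit in $N$.

The main tool comes from index theory. So and Su \cite{SS} proved the smoothness of the $L^2$-analytic torsion form by showing that the large time decay of a fiberwise heat operator holds in every Sobolev norm, although there is no spectral gap. Their argument, which adapts one of \'Alvarez L\'opez and Kordyukov \cite{AK} for Riemannian foliations, rests on the fact that transverse derivatives commute with the leafwise differential. The commutator with the Laplacian is then built from bounded operators and leafwise derivatives, and costs nothing at large time. Sobolev embedding finally gives pointwise estimates. The equation with coefficients \eqref{Coeff} is a leafwise equation for a linear foliation of $\T^m$, and the missing gap is the problem of small divisors. We use transverse regularity twice. It shows that the errors made in approximating by constant coefficient equations are summable over all scales. In a qualitative form, it shows that every limit of our operators has Lipschitz coefficients, so that unique continuation survives where the approximation fails.

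Several other ingredients are borrowed. Differentiating a regularized corrector equation on the torus goes back to Kozlov \cite{Ko}. The use of Diophantine approximation to separate scales is due to \cite{NZ2}, and Theorems \ref{Approx} and \ref{Limit} are related to the scale reductions of \cite{NZ1,NZ2}. We claim no priority over \cite{NWXZ} for an approximation of this kind. The iteration in Lemma \ref{Flat} is of the type used in \cite{AS}, and the covering scheme for the nodal set follows \cite{HL,LS}.

The paper has three further sections. Section 2 fixes the setting, recalls the classical results we need, and counts the resonant scales. Section 3 contains the transverse estimates and their two consequences. In Section 4 we prove the doubling inequality and the nodal estimate, and apply them to multiscale equations and to eigenfunctions.

\section{Preliminaries}
This section introduces the class of coefficients and a function that measures how far a length scale is from resonance.

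\subsection{The setting}
Fix integers $d\ge2$ and $m\ge1$, and numbers $0<\lambda\le1$ and $L>0$. Unless stated otherwise, constants depend only on $d,m,\lambda,L$. Let $\T^m=\R^m/\Z^m$ with its flat metric. Matrices are given the operator norm.

\begin{dfn}
Let $\cC$ be the set of fields $a(x)=A(Mx)$ on $\R^d$, where $M$ is any real $m\times d$ matrix, and $A$ is an $L$-Lipschitz map from $\T^m$ to symmetric $d\times d$ matrices with $\lambda\le A\le\lambda^{-1}$.
\end{dfn}

The field $y\mapsto a(x+ry)$ is given by the pair $(A(Mx+\cdot),\,rM)$. Hence $\cC$ is invariant under translations and dilations.

The images of the maps $x\mapsto\theta+Mx$ are the leaves of a linear foliation of $\T^m$. The leafwise gradient is $D=M^T\nabla_\theta$, so that $\nabla[\phi(Mx)]=(D\phi)(Mx)$. For $n\in\Z^m$ put
$$k_n:=2\pi M^Tn\in\R^d .$$
Then $D$ acts on $e^{2\pi in\cdot\theta}$ as multiplication by $ik_n$.

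An \emph{$a$-solution} is a real $H^1_{\rm loc}$ weak solution of $\dv(a\nabla u)=0$. We write
$$S_u(x,r):=\sup_{B_r(x)}|u|,\qquad Z(u):=\{u=0\}.$$
We call $v$ \emph{harmonic} if it is a $b$-solution for some constant symmetric matrix $b$ with $\lambda/2\le b\le2/\lambda$. Harmonic functions are real analytic and satisfy the usual interior derivative estimates, uniformly in $b$.

\subsection{Classical results}
In this subsection all fields are measurable and symmetric, with eigenvalues in $[\lambda,\lambda^{-1}]$.

By the estimates of Caccioppoli and De Giorgi--Nash--Moser \cite[Chapter 8]{GT}, there is $\alpha\in(0,1)$ such that every solution in $B_1$ satisfies
\begin{equation}\label{DGN}
\|u\|_{C^\alpha(B_{3/4})}+\|\nabla u\|_{L^2(B_{3/4})}\le C\|u\|_{L^2(B_1)} .
\end{equation}
Positive solutions satisfy the Harnack inequality.

\begin{lem}\label{UCP}\cite{GL}
Let $b$ be Lipschitz, and let $v\ne0$ be a $b$-solution in a connected open set $U$. Then $v$ does not vanish identically on any ball. If $\overline{B_1(x)}\subset U$, then
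$$\sup_{0<r\le1/2}S_v(x,2r)/S_v(x,r)<\infty .$$
\end{lem}

In \cite{GL} the doubling property is stated for $L^2$ averages, and \eqref{DGN} converts it to suprema. For $d=2$ one may add a dummy variable.

A sequence $a_j$ is said to \emph{$H$-converge} to $b$ on $\R^d$ if the following holds on every open set. Whenever $u_j\to u$ weakly in $H^1_{\rm loc}$ and $\dv(a_j\nabla u_j)$ converges strongly in $H^{-1}_{\rm loc}$, one has $a_j\nabla u_j\to b\nabla u$ weakly in $L^2_{\rm loc}$. It is immediate that $a_j(\cdot+h_j)$ then $H$-converges to $b(\cdot+h)$ whenever $h_j\to h$. The next result is due to Spagnolo and to Murat and Tartar.

\begin{lem}\label{Hconv}\cite{Ta}
Every sequence of fields has a subsequence that $H$-converges to a symmetric field with the same ellipticity bounds. If $a_j$ and $a_j'$ $H$-converge to $b$ and $b'$, and $a_j'\le c\,a_j$ for a constant $c>0$, then $b'\le c\,b$ almost everywhere.
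\end{lem}

\subsection{Resonant scales}
\begin{dfn}
For $r>0$ let
$$\kappa(r):=\min_{n\in\Z^m,\ k_n\neq0}\ \max\big\{|n|,\ r|k_n|,\ (r|k_n|)^{-1}\big\},$$
with $\kappa=\infty$ if $M=0$.
\end{dfn}

Thus $\kappa(r)$ is large when no low Fourier mode oscillates along the leaves at a wavelength comparable to $r$. Clearly $\kappa\ge1$, and
\begin{equation}\label{Slow}
s^{-1}\kappa(r)\le\kappa(sr)\le s\,\kappa(r)\qquad(s\ge1).
\end{equation}
The set $\{\kappa\le K\}$ is the finite union of the compact intervals $[(K|k_n|)^{-1},K|k_n|^{-1}]$, taken over $|n|\le K$ with $k_n\ne0$.

\begin{lem}\label{Count}
For every $\gamma>0$ and every $M$, one has $\int_0^\infty\kappa(r)^{-\gamma}\,\frac{dr}r\le C(m,\gamma)$.
\end{lem}
\begin{proof}
Let $K\ge1$. We use successive minima. Among the integer vectors of length at most $K$ choose $n_1,\dots,n_m$ in turn, so that $n_i$ minimizes $|k_n|$ outside the span of $n_1,\dots,n_{i-1}$. The numbers $\mu_i:=|k_{n_i}|$ are nondecreasing.

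Let $0<|n|\le K$, and write $n=\sum_{l\le i}c_ln_l$ with $c_i\ne0$. Then $|k_n|\ge\mu_i$ by the choice of $n_i$. Since $\det(n_1,\dots,n_m)$ is a nonzero integer, Cramer's rule and Hadamard's inequality give $|c_l|\le K^m$. Hence
$$\mu_i\le|k_n|\le mK^m\mu_i .$$
So $\{\kappa\le K\}$ is covered by the intervals $[(mK^{m+1}\mu_i)^{-1},K\mu_i^{-1}]$ with $\mu_i>0$. Its measure for $dr/r$ is therefore at most $m\log(mK^{m+2})$. Integrating this bound against $\gamma K^{-\gamma-1}dK$ over $[1,\infty)$ proves the lemma.
\end{proof}

\section{Large scale behavior of solutions}
We now show that solutions are close to harmonic functions at nonresonant scales, and that at all scales the limiting equations have Lipschitz coefficients.

\subsection{Transverse regularity of the resolvent}
The following lemma is the commutator estimate of \cite{AK,SS}, written for the resolvent in place of the heat operator. Replacing $M$ by $rM$ multiplies the leafwise operator by $r^2$. Uniformity in $M$ thus corresponds to uniformity in time in those papers.

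\begin{lem}\label{Transverse}
Let $0<\rho\le1$, and let $A'$ be a smooth symmetric field on $\T^m$ with $\lambda\le A'\le\lambda^{-1}$ and $|\partial^\beta A'|\le C_\beta\rho^{-|\beta|}$ for all multi-indices $\beta$. For $\xi\in\R^d$ the equation
\begin{equation}\label{Corrector}
\phi=D\cdot q,\qquad q:=A'(\xi+D\phi),
\end{equation}
has a smooth solution $\phi$ on $\T^m$, depending linearly on $\xi$. For every integer $s\ge0$,
$$\|\phi\|_{H^s}+\|D\phi\|_{H^s}+\|q\|_{H^s}\le C\rho^{-s}|\xi| ,$$
where $C$ depends on $s$ and the $C_\beta$, but not on $M$ or $\rho$.
\end{lem}
\begin{proof}
Let $W$ be the Hilbert space of $\phi\in L^2(\T^m)$ with $D\phi\in L^2$. For a vector field $F\in L^2$, the Lax--Milgram lemma gives a unique $RF\in W$ with
$$RF-D\cdot A'DRF=D\cdot F,\qquad \|RF\|_{L^2}+\|DRF\|_{L^2}\le C(\lambda)\|F\|_{L^2}.$$
We take $\phi=R(A'\xi)$.

Translations of $\T^m$ commute with $D$. Hence, for $\partial=\partial/\partial\theta_i$,
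$$[\partial,\,D\cdot A'D]=D\cdot(\partial A')D .$$
Applied to difference quotients, this shows that if $F\in H^1$, then $\partial RF$ lies in $W$ and equals $R(\partial F+(\partial A')DRF)$. By induction on $|\beta|$ we get $\partial^\beta\phi\in W$ and
$$\partial^\beta\phi=R\Big((\partial^\beta A')\xi+\sum_{0\ne\beta'\le\beta}\binom{\beta}{\beta'}(\partial^{\beta'}A')\,D\partial^{\beta-\beta'}\phi\Big).$$
The same induction gives $\|\partial^\beta\phi\|_{L^2}+\|D\partial^\beta\phi\|_{L^2}\le C\rho^{-|\beta|}|\xi|$. The bound for $q$ follows from the Leibniz rule.
\end{proof}

\subsection{Approximation by harmonic functions}
\begin{thm}\label{Approx}
There are constants $C_0,\gamma>0$ with the following property. Let $a\in\cC$ and put $\delta(r):=C_0\kappa(r)^{-\gamma}$. For every bounded $a$-solution $u$ in $B_r(x)$, there is a harmonic function $v$ in $B_{r/2}(x)$ with
$$\sup_{B_{r/2}(x)}|u-v|\le\delta(r)\,S_u(x,r).$$
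\end{thm}
\begin{proof}
We may assume that $M\ne0$, $x=0$, $r=1$ and $S_u(0,1)=1$. Put $K=\kappa(1)/2$. We may also assume that $K$ exceeds any given constant, since otherwise $v=0$ will do for large $C_0$.

Call $n$ \emph{slow} if $|n|\le K$ and $|k_n|\le1/K$, and \emph{fast} if $|n|\le K$ and $|k_n|\ge K$. By the definition of $\kappa$, every $n$ with $|n|\le K$ is slow or fast.

\emph{Step 1: the corrector.} Put $s=m+1$ and $\rho=K^{-1/(4s)}$. Let $A'$ be the mollification of $A$ at scale $\rho$, so that $|A-A'|\le L\rho$. Let $|\xi|=1$, and let $\phi,q$ solve \eqref{Corrector}. Since $s-1>m/2$, Lemma \ref{Transverse} and the Cauchy--Schwarz inequality bound the Fourier coefficients by
\begin{equation}\label{Wiener}
\sum_n(1+|n|)\big(|\hat\phi(n)|+|\widehat{D\phi}(n)|+|\hat q(n)|\big)\le C\rho^{-s}=CK^{1/4}.
\end{equation}
We have $\hat\phi(n)=ik_n\cdot\hat q(n)$ and $\widehat{D\phi}(n)=ik_n\hat\phi(n)$. So $K|\hat\phi(n)|$ is at most $|\hat q(n)|$ for slow $n$, at most $|\widehat{D\phi}(n)|$ for fast $n$, and at most $|n||\hat\phi(n)|$ for $|n|>K$. Therefore
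\begin{equation}\label{Small}
\sup|\phi|\le CK^{-3/4},\qquad \sup|q|\le CK^{1/4}.
\end{equation}

From now on we regard $\phi$, $q$ and $A'$ as functions on $\R^d$ by composing with $M$. With $p:=\xi+\nabla\phi$ we have
$$q=A'p,\qquad \dv q=\phi,\qquad q(x)=\sum_n\hat q(n)e^{ik_n\cdot x}.$$
Define a real matrix $\bar a$ by $\bar a\xi:=\sum_{n\text{ slow}}\hat q(n)$. Let $f\in H^1_0(B_1)$. For slow $n$ we have $|e^{ik_n\cdot x}-1|\le1/K$ on $B_1$. For fast $n$, integration by parts gives $|\int fe^{ik_n\cdot x}|\le\|\nabla f\|_{L^1}/K$. Using \eqref{Wiener} for these terms and for those with $|n|>K$, we obtain
\begin{equation}\label{Flux}
\Big|\int f\,(q-\bar a\xi)\Big|\le CK^{-3/4}\|f\|_{H^1}.
\end{equation}

\emph{Step 2: ellipticity.} Fix $\eta\in C_c^\infty(B_1)$ with $\eta\ge0$, $\int\eta=1$, and $\eta>0$ on $\overline{B_{3/4}}$. By \eqref{Small} and \eqref{Flux},
$$\int\eta p=\xi+O(K^{-3/4}),\qquad \int\eta q=\bar a\xi+O(K^{-3/4}),$$
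and
$$J:=\int\eta\,p\cdot q=\int\eta\,\xi\cdot q-\int\phi\,(\nabla\eta\cdot q+\eta\phi)=\xi\cdot\bar a\xi+O(K^{-1/2}).$$
Pointwise we have $p\cdot q\ge\lambda|p|^2$ and $p\cdot q\ge\lambda|q|^2$. So Jensen's inequality gives $J\ge\lambda|\int\eta p|^2$ and $J\ge\lambda|\int\eta q|^2$. For large $K$, the first inequality yields $\xi\cdot\bar a\xi\ge\lambda/2$ and the second yields $|\bar a\xi|\le2/\lambda$. Hence the symmetric part $b$ of $\bar a$ satisfies $\lambda/2\le b\le2/\lambda$. Moreover $J\le C$, so that
\begin{equation}\label{Energy}
\|p\|_{L^2(B_{3/4})}\le C .
\end{equation}

\emph{Step 3: an approximate equation.} Let $\phi_i,p_i,q_i$ correspond to the basis vector $\xi=e_i$. For $\psi\in C_c^\infty(B_{3/4})$ we test the equation for $u$ with the oscillating test function $\psi+\sum_i\phi_i\partial_i\psi$ (cf.\ \cite{Ta}). Its gradient is $\sum_i(p_i\partial_i\psi+\phi_i\nabla\partial_i\psi)$. We replace $a$ by $A'$, and use \eqref{DGN}, \eqref{Small}, \eqref{Energy} and $K^{-3/4}\le\rho$. This gives
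$$\Big|\sum_i\int\partial_i\psi\;q_i\cdot\nabla u\Big|\le C\rho\|\psi\|_{C^2}.$$
Now
$$\int\partial_i\psi\;q_i\cdot\nabla u=-\int u\,(\nabla\partial_i\psi\cdot q_i+\phi_i\,\partial_i\psi).$$
Applying \eqref{Flux} to $f=u\,\partial_l\partial_i\psi$, and \eqref{Small} to the last term, we conclude that
\begin{equation}\label{Weak}
\Big|\int u\,\dv(b\nabla\psi)\Big|\le C\rho\|\psi\|_{C^3}.
\end{equation}

\emph{Step 4: conclusion.} Put $\tau=\rho^{1/(d+3+\alpha)}$, which is at most $1/8$ for large $K$. Let $w$ be the convolution of $u$ with $\tau^{-d}\eta(\cdot/\tau)$. On $B_{1/2}$, \eqref{DGN} and \eqref{Weak} give
$$|u-w|\le C\tau^\alpha,\qquad |\dv(b\nabla w)|\le C\rho\tau^{-d-3}=C\tau^\alpha .$$
Let $v$ be the $b$-solution in $B_{1/2}$ with the boundary values of $w$. The maximum principle gives $|v-w|\le C\tau^\alpha$. Since $\tau^\alpha$ is a fixed negative power of $K$, the theorem follows.
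\end{proof}

By Lemma \ref{Count} and \eqref{Slow}, the function $\delta$ satisfies
\begin{equation}\label{Dini}
\int_0^\infty\delta(r)\,\frac{dr}r\le C,
\qquad
\delta(r)\le C\int_I\delta(s)\,\frac{ds}s\quad\text{for } I=[\tfrac r2,r]\text{ and }I=[r,2r].
\end{equation}

\subsection{Regularity of the limit operators}
Theorem \ref{Approx} gives nothing at a resonant scale. There we use that $H$-limits inherit the regularity of $A$ under translations of the torus.

\begin{thm}\label{Limit}
Every sequence $a_j\in\cC$ has a subsequence that $H$-converges to a Lipschitz field $b$. If $u_j$ are locally uniformly bounded $a_j$-solutions in an open set, then a further subsequence converges locally uniformly to a $b$-solution.
\end{thm}
\begin{proof}
By Lemma \ref{Hconv} we may assume that $a_j=A_j(M_j\,\cdot)$ $H$-converges to some $b$. The second assertion then follows from \eqref{DGN}. It remains to prove that $b$ is Lipschitz.

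The graphs $G_j=\{(h,M_jh):h\in\R^d\}$ are closed subgroups of $\R^d\times\T^m$. By Chabauty's compactness theorem \cite{Ch}, a subsequence converges to a closed subgroup $G$. This means that every element of $G$ is the limit of a sequence $g_j\in G_j$, and that every accumulation point of such a sequence lies in $G$.

Since $\T^m$ is compact, $G$ projects onto $\R^d$. As $G$ is a Lie group with countably many components, its Lie algebra also projects onto $\R^d$. So there is a matrix $\bar M$ with $(h,\bar Mh)\in G$ for all $h\in\R^d$.

Fix $h$, and choose $h_j\to h$ with $M_jh_j\to\bar Mh$ in $\T^m$. Let $\eps>L|\bar Mh|$. For large $j$ we have $|a_j(\cdot+h_j)-a_j|\le\eps$ everywhere. Hence each of the two fields $a_j(\cdot+h_j)$ and $a_j$ is at most $1+\eps/\lambda$ times the other. By Lemma \ref{Hconv} the same is true of $b(\cdot+h)$ and $b$. Therefore
$$\|b(\cdot+h)-b\|_{L^\infty}\le\lambda^{-2}L|\bar Mh|\qquad\text{for all }h,$$
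and $b$ agrees almost everywhere with a Lipschitz field.
\end{proof}

We do not bound $\bar M$, so the Lipschitz constant of $b$ depends on the sequence. This will be enough.

\section{Uniform unique continuation}
In this section we combine Theorems \ref{Approx} and \ref{Limit} to prove \eqref{Goal}. Throughout, $a\in\cC$ and $u$ is a bounded $a$-solution.

\subsection{The doubling inequality}
At a nonresonant scale, a bound on the growth of $u$ passes to the next scale without loss.

\begin{lem}\label{Three}
For each integer $\nu\ge0$ there are $K\ge1$ and a power of two $P\ge4$, depending on $\nu$, with the following property. If $u$ is defined in $B_{Pr}(x)$ and $\kappa(r)>K$, then
$$S_u(x,Pr)\le P^{\nu+\frac12}S_u(x,r)\quad\Longrightarrow\quad S_u(x,r)\le P^{\nu+\frac12}S_u(x,r/P).$$
\end{lem}
\begin{proof}
We may assume that $x=0$, $r=1$ and $S_u(0,1)=1$. Given $P$, by \eqref{Slow} we can choose $K$ so that $\kappa(1)>K$ implies $\delta(P)\le P^{-2\nu-2}$. Theorem \ref{Approx} then gives a harmonic $v$ with
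$$|u-v|\le P^{-\nu-\frac32},\qquad |v|\le2P^{\nu+\frac12}\qquad\text{on }B_{P/2}.$$
Let $T$ be the Taylor polynomial of degree $\nu$ of $v$ at $0$. The interior estimates give $|v-T|(y)\le C_\nu P^{-1/2}|y|^{\nu+1}$ for $|y|\le1$. Hence
$$|u-T|\le C_\nu P^{-\frac12}\ \text{ on }B_1,\qquad |u-T|\le C_\nu P^{-\nu-\frac32}\ \text{ on }B_{1/P}.$$
For large $P$ the first bound gives $\sup_{B_1}|T|\ge1/2$. Since $T$ has degree at most $\nu$, it follows that $\sup_{B_{1/P}}|T|\ge c_\nu P^{-\nu}$. The second bound now gives $S_u(0,1/P)\ge P^{-\nu-1/2}$, once $P$ is large in terms of $\nu$.
\end{proof}

The threshold $K$ depends on the rate of growth. That rate may increase each time a resonant scale is crossed, and a larger $K$ makes more scales resonant. The next proof shows that this process stops after at most $m$ rounds.

\begin{thm}\label{Doubling}
For each $N\ge1$ there is $C=C(d,m,\lambda,L,N)$ with the following property. Let $a\in\cC$, and let $u\ne0$ be a bounded $a$-solution in $B_2$ satisfying \eqref{Hyp}. Then for $|x|\le1$ and $0<r\le1/2$,
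$$\sup_{B_2}|u|\le C\,S_u(x,\tfrac12),\qquad S_u(x,2r)\le C\,S_u(x,r).$$
\end{thm}
\begin{proof}
We normalize $\sup_{B_2}|u|=1$. Suppose the first inequality fails along a sequence. By Theorem \ref{Limit}, a subsequence converges to a solution of an equation with Lipschitz coefficients. The limit is nonzero by \eqref{Hyp}, and it vanishes on a ball. This contradicts Lemma \ref{UCP}.

Suppose now that the second inequality fails. Then there are $a_j=A_j(M_j\,\cdot)$, solutions $u_j$, points $|x_j|\le1$ and radii $r_j\le1/2$ with $f_j(r_j)\to\infty$, where
$$S_j(r):=S_{u_j}(x_j,r),\qquad f_j(r):=S_j(2r)/S_j(r).$$
Each $a_j$ is Lipschitz, so $S_j>0$ by Lemma \ref{UCP}. Let $\kappa_j$ be the function $\kappa$ of $M_j$. Call a sequence $t_j\in(0,1/2]$ \emph{controlled} if
$$\sup_j\ \sup_{t_j\le r\le1/2}f_j(r)<\infty .$$
By the first inequality, the constant sequence $1/2$ is controlled.

\emph{Claim. If $(t_j)$ is controlled, then after passing to a subsequence there are a controlled sequence $(t_j')$, a vector $n\in\Z^m$ and a number $K$ such that}
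\begin{equation}\label{Claim}
t_j'/t_j\to0,\qquad K^{-1}\le2\pi\,t_j'\,|M_j^Tn|\le K .
\end{equation}

To prove the claim, consider $v_j(y)=u_j(x_j+t_jy)/S_j(2t_j)$ on $B_2$. These functions solve equations with coefficients in $\cC$. They satisfy $|v_j|\le1$, and $\sup_{B_1}|v_j|=1/f_j(t_j)$ is bounded below. By Theorem \ref{Limit} we may assume that they converge locally uniformly to a solution $v\ne0$ of an equation with Lipschitz coefficients.

For each fixed $\tau>0$, the ratio $f_j(t_jr)$ converges to $S_v(0,2r)/S_v(0,r)$ uniformly in $r\in[\tau,1/2]$. By Lemma \ref{UCP} the limit has a bound independent of $\tau$. For $r\in[1/2,1]$ we have $f_j(t_jr)\le1/\sup_{B_{1/2}}|v_j|$, which is also bounded. A diagonal argument therefore gives a controlled sequence $(R_j)$ with $R_j/t_j\to0$.

Choose $\nu$ with $f_j\le2^\nu$ on $[R_j,1/2]$ for all $j$, and take $P$ and $K$ from Lemma \ref{Three}. For large $j$ we have $PR_j\le1/2$, and hence $S_j(PR_j)\le P^\nu S_j(R_j)$. Let $t_j'$ be the largest $r\le R_j$ with $\kappa_j(r)\le K$, and let $t_j'=0$ if there is no such $r$. Put $\rho_i=P^{-i}R_j$. Repeated use of Lemma \ref{Three} gives
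$$S_j(\rho_i)\le P^{\nu+\frac12}S_j(\rho_{i+1})$$
for $i=-1$ and for all $i\ge0$ with $\rho_i>t_j'$.

Let $r>0$ satisfy $t_j'\le r<R_j$, and choose $i\ge0$ with $\rho_{i+1}\le r<\rho_i$. Then
$$f_j(r)\le S_j(\rho_{i-1})/S_j(\rho_{i+1})\le P^{2\nu+1}.$$
Since $f_j(r_j)\to\infty$, we must have $t_j'>0$ for large $j$, and $(t_j')$ is controlled. As $\kappa_j(t_j')\le K$, the inequalities in \eqref{Claim} hold for some $n$ with $|n|\le K$. Along a subsequence this $n$ is independent of $j$. This proves the claim.

Apply the claim $m+1$ times, starting from $t_j=1/2$. We obtain $n_1,\dots,n_{m+1}\in\Z^m$ such that, along a subsequence,
$$M_j^Tn_i\ne0,\qquad |M_j^Tn_i|/|M_j^Tn_{i+1}|\to0 .$$
Hence no $n_i$ is a linear combination of its predecessors. This is impossible for $m+1$ vectors in $\R^m$.
\end{proof}

\subsection{The nodal set}
So far we have only used that $\delta$ is small at nonresonant scales. To bound the measure of the nodal set we also need its summability.

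Call a ball $B_\rho(y)$ \emph{$\eps$-flat} for $u$ if $u$ is defined on $B_{2\rho}(y)$ and satisfies $|u-\ell|\le\eps\rho|\nabla\ell|$ there, for some nonconstant affine function $\ell$. A set is \emph{$t$-separated} if its distinct points are at distance at least $t$.

\begin{lem}\label{Flat}
There is $\eps_0>0$ with the following property. Suppose that $B_\rho(y)$ is $\eps_0$-flat for $u$, that $0<t\le\rho$, and that $\int_t^{2\rho}\delta(s)\,ds/s\le\eps_0$. Then every $t$-separated subset of $Z(u)\cap B_\rho(y)$ has at most $C(\rho/t)^{d-1}$ points.
\end{lem}
\begin{proof}
Normalize $|\nabla\ell|=1$ and fix $z\in B_\rho(y)$. Let $\rho_i=\vartheta^i\rho$, where $\vartheta\le1/4$ is chosen below, and put $\delta_i=\delta(\rho_i)$. By \eqref{Dini}, $\sum_{\rho_i\ge t}\delta_i\le C\eps_0$. Starting from $\ell_0=\ell$, we construct affine functions $\ell_i$, and we write
$$E_i:=\rho_i^{-1}\sup_{B_{\rho_i}(z)}|u-\ell_i| .$$

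Suppose that $\rho_i\ge t$, $E_i\le1$ and $|\nabla\ell_i|\le2$. Then $|u-u(z)|\le4\rho_i$ on $B_{\rho_i}(z)$. Theorem \ref{Approx}, applied to $u-u(z)$, gives a harmonic $v$ with $|u-v|\le4\delta_i\rho_i$ on $B_{\rho_i/2}(z)$. Let $\ell_{i+1}$ be the first order Taylor polynomial of $v$ at $z$. The interior estimates for the harmonic function $v-\ell_i$ give
$$|\nabla\ell_{i+1}-\nabla\ell_i|\le C_1(E_i+4\delta_i),\qquad
E_{i+1}\le C_1\vartheta(E_i+4\delta_i)+4\delta_i/\vartheta .$$
Fix $\vartheta$ with $C_1\vartheta\le1/2$. Then $E_{i+1}\le E_i/2+C\delta_i$. Summing these inequalities, we find $\sum_{l\le i+1}E_l\le C\eps_0$ and $|\nabla\ell_{i+1}-\nabla\ell|\le C\eps_0$. For small $\eps_0$ the construction can therefore be continued, and
$$E_i+|\nabla\ell_i-\nabla\ell|\le C\eps_0\qquad\text{whenever }\rho_i\ge t .$$

Now let $z,z'\in Z(u)\cap B_\rho(y)$ with $|z-z'|\ge t$. If $|z-z'|<\rho$, choose $i$ with $\rho_{i+1}\le|z-z'|<\rho_i$. Then $|\nabla\ell_i\cdot(z-z')|\le2E_i\rho_i$, and hence
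$$|\nabla\ell\cdot(z-z')|\le C\eps_0|z-z'| .$$
If $|z-z'|\ge\rho$, the same bound follows directly from flatness. So for small $\eps_0$, the orthogonal projection along $\nabla\ell$ maps a $t$-separated subset of $Z(u)\cap B_\rho(y)$ injectively onto a $t/2$-separated subset of a $(d-1)$-dimensional ball of radius $\rho$.
\end{proof}

\begin{lem}\label{Cover}
For each $N_1\ge1$ there are $\eps_1,c>0$ and $n_0$ with the following property. Suppose that $u$ is defined in $B_{4r}(x)$, with
$$0<S_u(x,4r)\le N_1S_u(x,r),\qquad \delta(4r)\le\eps_1 .$$
Then $Z(u)\cap\overline{B_r(x)}$ is covered by at most $n_0$ open balls with radii in $[cr,r/4]$. All of them are $\eps_0$-flat for $u$, except for a subfamily whose radii $r_i$ satisfy $\sum_i(2r_i)^{d-1}\le r^{d-1}/2$.
\end{lem}
\begin{proof}
We may assume that $x=0$, $r=1$ and $S_u(0,4)=1$. Let $\mathcal K$ be the set of harmonic functions $v$ in $B_2$ with $|v|\le2$ and $\sup_{B_1}|v|\ge1/(2N_1)$. It is compact for uniform convergence on $\overline{B_{3/2}}$. If $\eps_1\le1/(2N_1)$, then Theorem \ref{Approx} shows that $u$ is within $\eps_1$ of an element of $\mathcal K$.

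Let $v\in\mathcal K$. We first recall why $\Sigma=\{v=0,\ \nabla v=0\}$ has $\cH^{d-1}$ measure zero. At a point of $\Sigma$ the function $v$ vanishes to some finite order $k\ge2$. There, some derivative $w=\partial^\beta v$ with $|\beta|=k-2$ has nonzero Hessian. Since $w$ is harmonic, this Hessian has rank at least two. The nearby points of order $k$ lie in $\{\nabla w=0\}$, and hence in a submanifold of codimension two. So $\Sigma$ is contained in countably many such submanifolds.

We can therefore cover $\Sigma\cap\overline{B_1}$ by finitely many open balls with $r_i\le1/4$ and $\sum(2r_i)^{d-1}\le1/2$. The part of $Z(v)\cap\overline{B_1}$ outside these balls is compact, and $\nabla v\ne0$ on it. Cover it by finitely many balls centered on it, of radius at most $1/4$, that are $\eps_0/2$-flat for $v$. On the rest of $\overline{B_1}$, the function $|v|$ has a positive lower bound. Hence there is $\sigma(v)>0$ such that the same balls satisfy the covering and flatness assertions for every function within $2\sigma(v)$ of $v$ on $\overline{B_{3/2}}$.

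Finitely many of the $\sigma(v)$-neighborhoods cover $\mathcal K$. Take $\eps_1$ smaller than the corresponding numbers $\sigma(v)$, and read off $c$ and $n_0$ from the corresponding finitely many families of balls.
\end{proof}

\begin{thm}\label{Nodal}
Let $u$ be as in Theorem \ref{Doubling}. For every $0<t\le1$, the set $E=Z(u)\cap\overline{B_1}$ can be covered by $Ct^{1-d}$ balls of radius $t$, where $C=C(d,m,\lambda,L,N)$. In particular,
$$\cH^{d-1}(E)\le C,\qquad \big|\{x\in\R^d:\operatorname{dist}(x,E)\le t\}\big|\le Ct .$$
\end{thm}
\begin{proof}
In this proof constants may depend on $N$. We may assume $E\neq\emptyset$. For $t\le r$, let $\cN(r,t)$ be the least number such that, for every $x\in E$, the set $E\cap\overline{B_r(x)}$ can be covered by $\cN(r,t)$ closed balls of radius $t$ centered in $E$. Then
\begin{equation}\label{Submult}
\cN(r,t)\le C(r/t)^d,\qquad \cN(r,t)\le\cN(r,s)\,\cN(s,t)\quad(t\le s\le r).
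\end{equation}

By Theorem \ref{Doubling} there is $N_1$ with $0<S_u(x,4r)\le N_1S_u(x,r)$ for all $x\in E$ and $r\le1/4$. Take $\eps_1,c,n_0$ from Lemma \ref{Cover}. By \eqref{Dini} there is $\eps_2\in(0,\eps_0]$ such that $\int_{2r}^{4r}\delta(s)\,ds/s\le\eps_2$ implies $\delta(4r)\le\eps_1$. We claim that for some constant $C_2$,
\begin{equation}\label{Run}
\cN(r,t)\le C_2(r/t)^{d-1}\qquad\text{if }\ t\le r\le\tfrac14\ \text{ and }\ \int_t^{4r}\delta(s)\,\frac{ds}s\le\eps_2 .
\end{equation}

We argue by induction on $\lceil\log_2(r/t)\rceil$. If $t>cr$, then \eqref{Run} follows from \eqref{Submult} for large $C_2$. Let $t\le cr$ and $x\in E$, and cover $E\cap\overline{B_r(x)}$ as in Lemma \ref{Cover}. By Lemma \ref{Flat}, the part of $E$ in each flat ball is covered by $C(r/t)^{d-1}$ closed balls of radius $t$ centered in $E$. Each exceptional ball that meets $E$ lies in a ball centered in $E$ whose radius $2r_i$ belongs to $[t,r/2]$. The induction hypothesis applies to these. Altogether we need at most
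$$n_0C(r/t)^{d-1}+C_2\sum_i(2r_i/t)^{d-1}\le\big(n_0C+\tfrac12C_2\big)(r/t)^{d-1}$$
balls. This proves \eqref{Run}, provided $C_2\ge2n_0C$.

Now fix $t<1$. By \eqref{Dini} there is a partition $t=t_0<t_1<\dots<t_p=1$ with
$$p\le C/\eps_2+1,\qquad \int_{t_i}^{t_{i+1}}\delta(s)\,\frac{ds}s\le\eps_2\quad\text{for all }i.$$
For each $i$ we have $\cN(t_{i+1},t_i)\le C(t_{i+1}/t_i)^{d-1}$. This follows from \eqref{Submult} if $t_{i+1}\le4t_i$, and otherwise from \eqref{Submult} together with \eqref{Run} for $r=t_{i+1}/4$. Multiplying these bounds, we obtain
$$\cN(2,t)\le\cN(2,1)\,C^p\,t^{1-d}.$$
Since $p$ is bounded independently of $t$ and $M$, and $E$ has diameter at most $2$, the theorem follows.
\end{proof}

\subsection{Applications: multiscale equations and eigenfunctions}
We first state the result for finitely many scales, allowing also a slow variable.

\begin{cor}
Let $A(x,y_1,\dots,y_n)$ be symmetric and $L$-Lipschitz on $[-2,2]^d\times(\T^d)^n$, with $\lambda\le A\le\lambda^{-1}$. Let $\eps_1,\dots,\eps_n>0$ be arbitrary. If $u\ne0$ is a bounded solution of
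$$\dv\big(A(x,x/\eps_1,\dots,x/\eps_n)\nabla u\big)=0\qquad\text{in }B_2$$
satisfying \eqref{Hyp}, then \eqref{Goal} holds with $C=C(d,n,\lambda,L,N)$.
\end{cor}
\begin{proof}
Even reflection extends $A$ to a Lipschitz field that is $8$-periodic in each coordinate of $x$. The coefficient then has the form \eqref{Coeff} with $m=(n+1)d$, with Lipschitz constant at most $8L$, and with $Mx=(x/8,x/\eps_1,\dots,x/\eps_n)$. Apply Theorems \ref{Doubling} and \ref{Nodal}.
\end{proof}

Together, the two theorems give propagation of smallness from measurable sets.

\begin{cor}
Let $u$ be as in Theorem \ref{Doubling}. There are $C$ and $\sigma$, depending only on $d,m,\lambda,L,N$, such that for every $F\subset B_{1/2}$ of positive measure,
$$\sup_{B_2}|u|\le C|F|^{-\sigma}\sup_F|u| .$$
\end{cor}
\begin{proof}
Let $t=c|F|$, with $c$ so small that $t\le1/2$ and the $t$-neighborhood of $Z(u)\cap\overline{B_1}$ has measure less than $|F|$. This is possible by Theorem \ref{Nodal}. Then some $x\in F$ has the property that $u$ has no zero in $B_t(x)$. The Harnack inequality gives $|u(x)|\ge c'S_u(x,t/2)$. Iterating Theorem \ref{Doubling} gives $S_u(x,t/2)\ge c''t^\sigma\sup_{B_2}|u|$.
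\end{proof}

Finally we consider eigenfunctions on a torus, for which no hypothesis like \eqref{Hyp} is needed. The metrics below have, in general, no curvature bound independent of $M$.

\begin{cor}
Let $G$ be a Lipschitz field of positive definite symmetric $d\times d$ matrices on $\T^m$, and let $\Lambda>0$. There is $C=C(G,\Lambda)$ with the following property. For every integer matrix $M$, each eigenfunction $u$ of the Laplacian of the metric $g(x)=G(Mx)$ on $\T^d$ with eigenvalue $\mu\le\Lambda$ satisfies $\cH^{d-1}(Z(u))\le C$.
\end{cor}
\begin{proof}
Put $\varrho=\sqrt{\det g}$ and lift $u$ to $\R^d$. The function $w(x,y)=u(x)e^{\sqrt\mu\,y}$ is a solution on $\R^{d+1}$ for the field $\operatorname{diag}(\varrho g^{-1},\varrho)$. This field belongs to the class $\cC$ in dimension $d+1$, with $\lambda$ and $L$ depending only on $G$.

Let $R=2\sqrt d$. By periodicity, $\sup_{B_{2R}}|w|\le e^{2R\sqrt\Lambda}\sup_{B_R}|w|$. So by Theorem \ref{Nodal}, the $t$-neighborhood of $Z(w)\cap\overline{B_R}$ has volume at most $Ct$ for $t\le1$. This neighborhood contains $U_t\times[-1,1]$, where $U_t$ is the $t$-neighborhood of $Z(u)\cap[0,1]^d$ in $\R^d$. Hence $|U_t|\le Ct$. It follows that a maximal $t$-separated subset of $Z(u)\cap[0,1]^d$ has at most $Ct^{1-d}$ points. Letting $t\to0$ gives the result.
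\end{proof}

\begin{rem}
For $d\ge3$, the Lipschitz condition on $A$ in Theorem \ref{Doubling} cannot be replaced by H\"older continuity. The class would then contain Miller's equations \cite{Mi}, which have nonzero solutions vanishing on an open set.
\end{rem}

\begin{rem}
Our estimates are interior ones, and the compactness arguments in Theorem \ref{Doubling} and Lemma \ref{Cover} give no rate in $N$. We do not obtain explicit bounds like those of \cite{KZZ}. Nor do we treat coefficients with infinitely many scales, for which Lipschitz estimates under a separation condition are proved in \cite{SXZ}.
\end{rem}

\end{document}
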